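# Volume polynomials: dependence on the characteristic and undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Volume polynomials over a field are the limits of the intersection polynomials of nef divisors on projective varieties. We prove that this class depends on the field: the basis generating polynomial of the Fano plane, or of any finite projective plane, is not a volume polynomial in characteristic zero. We also prove that, over every field and in every degree at least three, the set of volume polynomials in sufficiently many variables is not semialgebraic, and that membership in it is undecidable. The same holds for volume polynomials of convex bodies. In particular, the relations among mixed volumes of convex bodies in $\mathbb R^3$ cannot be described by finitely many polynomial inequalities.

## 1. Introduction

Let $k$ be an algebraically closed field. Following Grund, Huh, Michałek, Süss and Wang [GHMSW], a *realizable volume polynomial over $k$* is a polynomial
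$$\frac{\lambda}{d!}(x_1D_1+\dots+x_nD_n)^d,$$
where $\lambda\in\mathbb Q_{\ge0}$ and the $D_i$ are semiample divisors on an irreducible $d$-dimensional projective variety over $k$. A *volume polynomial over $k$* is a limit of realizable ones. The set $\mathcal V^d_n(k)$ of volume polynomials depends at most on the characteristic of $k$ [GHMSW, Proposition 2.10].

Let $\mathcal C^d_n$ be the set of polynomials $\operatorname{vol}(x_1K_1+\dots+x_nK_n)$, where the $K_i\subset\mathbb R^d$ are nonempty compact convex sets. Let $\mathcal Z^d_n$ be the subset coming from zonoids. Toric geometry [Fu, §5.4] gives
$$\mathcal Z^d_n\subseteq\mathcal C^d_n\subseteq\mathcal V^d_n(k).$$
The *realization problem* asks for a description of these sets; see the survey [Hu2]. For $\mathcal C^d_n$ it is known as Alexandrov's problem or the Heine–Shephard problem.

### Previous results

If $n\le2$ or $d\le2$, then $\mathcal V^d_n(k)$ is the set of Lorentzian polynomials [Sh, Hu1, HHMWW]. It is then semialgebraic and independent of $k$. The set $\mathcal C^d_n$ was determined by Shephard for $n=2$ [Sh] and by Heine for $(d,n)=(2,3)$ [He]. Averkov, Borger and Soprunov ask whether it is always semialgebraic [ABS, Problem 6.3].

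In general, volume polynomials are Lorentzian [BH], satisfy the reverse Khovanskii–Teissier inequalities [LX, JL] and the correlation inequalities of [HMWX], and are preserved by covolume operators [GHMSW]. All these conditions hold in every characteristic. Zeng [Ze] derives further inequalities in degree at least four from the Hodge–Riemann relations.

The Fano polynomial is *realizable* only in characteristic two [GHMSW, Example 5.5]. That argument uses algebraic matroids and does not pass to limits. The authors of [GHMSW] leave open whether the Fano polynomial is a volume polynomial in other characteristics, and whether $\mathcal V^d_n(k)$ depends on $k$ at all.

### New results

**Theorem A.** *Let $\Pi$ be a finite projective plane. Let $f$ be a cubic form, in variables indexed by the points of $\Pi$, whose monomials are exactly the $x_ax_bx_c$ with $a,b,c$ not collinear. Then $f$ is not a volume polynomial in characteristic zero.*

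*Consequently, for every prime $p$,*
$$\mathcal V^d_n(\overline{\mathbb F}_p)\not\subseteq\mathcal V^d_n(\mathbb C)$$
*if $d=3$ and $n\ge p^2+p+1$, or if $d>3$ and $n\ge p^2+p+2$.*

**Theorem B.** *Let $d\ge3$ and $n\ge303$, and let $k$ be arbitrary. Let $\mathcal S$ be any set with $\mathcal Z^d_n\subseteq\mathcal S\subseteq\mathcal V^d_n(k)$.*

1. *No algorithm decides whether a given form with rational coefficients belongs to $\mathcal S$.*
2. *There is a family of forms $f_t$, with coefficients in $\mathbb Q[t]$, such that for real $t\ge0$ we have $f_t\in\mathcal S$ if and only if $t$ is an integer. Hence $\mathcal S$ is not semialgebraic, nor definable in any o-minimal structure.*

For $\mathcal V^d_n(k)$, the bound $d\ge3$ is optimal in both theorems. We do not decide whether the Fano polynomial is a volume polynomial in odd characteristic.

Theorem B follows from a universality theorem. For matrices $M_0,M_1$ and a binary word $w=a_1\cdots a_r$, possibly empty, put $M_w=M_{a_1}\cdots M_{a_r}$.

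**Theorem C.** *Given nonnegative rational $m\times m$ matrices $M_0,M_1$ and a column vector $b\in\mathbb Q^m_{\ge0}$, one can compute a cubic form $f_u$ in $n=4m+222$ variables with the following properties. Its coefficients are rational polynomials in a row vector $u$. For every $u\in\mathbb R^m$ and every $k$, the following are equivalent:*

1. *$uM_wb\ge0$ for every word $w$;*
2. *$f_u\in\mathcal Z^3_n$;*
3. *$f_u\in\mathcal V^3_n(k)$.*

Both proofs start from Lemma 2.1, by which approximate equalities among intersection numbers force a difference of nef divisors to be nearly effective. In Section 3 we use the resulting effective divisors to reconstruct the building of $\Pi$ from filtrations on a space of sections. Over $\mathbb C$, this contradicts a spectral gap inequality for Hermitian metrics. In Section 4 we use them to run a recursion on the volume functions of surfaces. The two sections are independent.

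### Reductions

Adding unused variables does not affect membership in any of our sets. If $f\in\mathcal Z^3_n$ or $f\in\mathcal V^3_n(k)$, then $x_0^{d-3}f$ lies in the corresponding set in degree $d$: take a product with a cube or a projective space. Conversely, if $x_0^{d-3}f$ is a volume polynomial, then so is $f$, because partial derivatives preserve volume polynomials [GHMSW, Corollary 1.4]. So it suffices to treat cubics.

The basis generating polynomial of $\mathbb P^2(\mathbb F_p)$ is realized in characteristic $p$ by the closure of a linear space in a product of projective lines [AB]. Thus the second assertion of Theorem A follows from the first.

*Proof of Theorem B from Theorem C.* Given two stochastic rational $20\times20$ matrices $P_0,P_1$, it is undecidable whether some product $P_w$ has $(2,1)$ entry greater than $1/20$. This is Hirvensalo's sharpening of a theorem of Blondel and Canterini, in the form proved in [Ro]. Take
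$$M_a=P_a^{T},\qquad b=e_2,\qquad u=\tfrac1{20}(1,\dots,1)-e_1^T.$$
Condition (1) of Theorem C then says that no such product exists. This proves the first assertion.

For the second, take $m=3$, $M_1=0$ and $b=e_1$, and let $M_0$ be the lower triangular unipotent Jordan block. Then $M_0^rb=(1,r,\binom r2)^T$. For $u=(t^2+t,-2t,2)$ we get
$$uM_0^rb=(r-t)(r-t-1).$$
For $t\ge0$, this is nonnegative for all integers $r\ge0$ exactly when $t$ is an integer. ∎

## 2. Forcing effectivity

A *model* of a projective variety $X$ is a normal projective variety with a birational morphism to $X$. We omit pullbacks from the notation. A *nef minorant* of $L\in N^1(X)_{\mathbb R}$ is a nef class $P$ on a model such that $L-P$ is pseudoeffective.

On a threefold, the product of a pseudoeffective class with two nef classes is nonnegative. Products of nef classes are therefore monotone in each factor. We also use the following facts, valid in every characteristic.

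**(F1) Hodge index theorem.** For $B$ nef on a threefold, the form $(L,L')\mapsto LL'B$ has at most one positive eigenvalue. Hence for nef $P,Q,R$,
$$(P^2B)(Q^2B)\le(PQB)^2,\qquad (P^2B)(QRB)\le2(PQB)(PRB).$$

**(F2) Reverse Khovanskii–Teissier inequality** [JL]. For nef $P,G,B$ on a threefold,
$$(P^3)(GB^2)\le3(P^2G)(PB^2).$$

**(F3) Fujita approximation and differentiability** ([BFJ]; [Cu] over any field). On a projective variety of dimension $d$, the volume is continuous on $N^1(X)_{\mathbb R}$ and $C^1$ on the big cone. For $L$ big and $B$ nef,
$$\operatorname{vol}(L)=\sup_P P^d,\qquad \frac{d}{dt}\Big|_{t=0}\operatorname{vol}(L+tB)=d\,\sup_P P^{d-1}B,$$
where $P$ runs over the nef minorants of $L$.

The next lemma is a quantitative algebraic analogue of the theorems of Favard and Bol on tangential bodies; see [Sc, §7.6]. Its proof follows that of the Diskant inequality in [BFJ].

**Lemma 2.1.** *Let $A,B$ be nef and big classes on a projective threefold, and put $a_j=A^{3-j}B^j$. Then $A-tB$ is big for*
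$$0\le t<\frac{a_1}{a_2}\left(1-\sqrt[3]{1-a_0a_2/a_1^2}\right).$$
*In particular, if $a_0,a_1,a_2$ tend to the same positive limit along a sequence of threefolds, then for each $\varepsilon>0$ the class $A-(1-\varepsilon)B$ is eventually big.*

*Proof.* Let $\theta=\sup\{t:A-tB\text{ is big}\}$. For $0\le t<\theta$ and any nef minorant $P$ of $A-tB$, (F1) gives
$$P^2B\le (PAB)^2/a_1\le(a_1-ta_2)^2/a_1.$$
Since $\operatorname{vol}(A-\theta B)=0$, (F3) gives
$$a_0\le\frac3{a_1}\int_0^\theta(a_1-ta_2)^2\,dt=\frac{a_1^2}{a_2}\left(1-(1-\theta a_2/a_1)^3\right).$$
Solving for $\theta$ proves the lemma. ∎

**Approximating sequences.** Let $f\in\mathcal V^3_n(k)$. After normalizing the varieties, and perturbing and rescaling the divisors, we obtain normal projective threefolds $X_\nu$ with ample $\mathbb Q$-divisors $D_{1,\nu},\dots,D_{n,\nu}$ such that
$$D_{a,\nu}D_{b,\nu}D_{c,\nu}\longrightarrow\partial_a\partial_b\partial_cf\qquad(\nu\to\infty).$$
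We usually omit $\nu$. For sequences of real numbers, $x\approx y$ means $x-y\to0$, and $x\lesssim y$ means $\limsup(x-y)\le0$.

## 3. Projective planes: proof of Theorem A

Let $\Pi$ have order $q\ge2$, so that it has $n=q^2+q+1$ points and $n$ lines. A *triangle* is a noncollinear triple of points. Suppose that a form $f$ as in Theorem A is a volume polynomial in characteristic zero. We may take $k=\mathbb C$.

### 3.1. Normalizing the coefficients

Put $c_{abx}=\partial_a\partial_b\partial_xf$. We show that a positive rescaling of the variables makes all the nonzero $c_{abx}$ equal to $1$.

Let $x,y,z$ be distinct collinear points. By (F1), the matrix $(c_{zij})_{i,j}$ has at most one positive eigenvalue. The coordinate vectors of $x$ and $y$ span a totally isotropic subspace, so they are dependent modulo the kernel. Thus there is $\rho_z(x,y)>0$ with
$$c_{zjx}=\rho_z(x,y)\,c_{zjy}\quad\text{for all }j.$$
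It follows that the function $x\mapsto c_{abx}$ depends, up to a scalar, only on the line $\overline{ab}$. It also follows that, for distinct $x,y\notin\overline{ab}$,
$$c_{abx}/c_{aby}=\rho_z(x,y),\qquad z=\overline{ab}\cap\overline{xy}.$$

Let $x,y,w$ be a triangle. If a line missing its vertices meets its sides in $z,z',z''$, we obtain
$$\rho_z(x,y)\,\rho_{z'}(y,w)\,\rho_{z''}(w,x)=1.$$
Fix $z$ and multiply over the $q-1$ such lines through $z$. Each nonvertex point of the other two sides occurs once. Hence $\rho_z(x,y)=\rho(x,y)$ is independent of $z$.

Now $\rho(x,y)\rho(y,w)\rho(w,x)=1$ for triangles. Using a point off the line, we get the same for collinear triples. So $\rho(x,y)=t_x/t_y$ for some positive numbers $t_x$. The ratio $c_{abx}/(t_at_bt_x)$ is unchanged when one vertex of a triangle is exchanged, and is therefore constant.

Positive rescalings preserve $\mathcal V^3_n(k)$. We thus have an approximating sequence with
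$$D_aD_bD_c\approx\begin{cases}1&\text{if }a,b,c\text{ is a triangle},\\0&\text{otherwise.}\end{cases}$$

### 3.2. Effective divisors attached to lines

For each line $\ell$, put
$$S=\frac1{q^2}\sum_iD_i,\qquad T_\ell=\frac1q\sum_{i\in\ell}D_i,\qquad E_\ell=S-T_\ell,\qquad\beta=\frac{q-1}{q^2}.$$
Counting incidences gives $SD_aD_b\approx1$ for $a\ne b$, and
$$E_\ell D_aD_b\approx\begin{cases}1&\text{if }a,b\text{ are distinct points of }\ell,\\0&\text{otherwise.}\end{cases}\tag{3.1}$$
It also gives the exact identities
$$D_i=\sum_{\ell\not\ni i}E_\ell,\qquad S=\sum_\ell E_\ell.\tag{3.2}$$

Write $E_\ell=A-B$ with $A=q^{-2}\sum_{i\notin\ell}D_i$ and $B=\beta\sum_{i\in\ell}D_i$. By (3.1), $E_\ell AD_j\approx0$ for all $j$. So $A^3$, $A^2B$ and $AB^2$ have the same limit. It is positive because the complement of $\ell$ contains a triangle. By Lemma 2.1, there are positive rationals $\varepsilon_\nu\to0$ such that every $E_\ell+\varepsilon_\nu S$ is big.

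Replacing each $D_i$ by $D_i+\varepsilon_\nu q^2S$ replaces $E_\ell$ by $E_\ell+\varepsilon_\nu S$ and does not change the limits. So we may assume that every $E_\ell$ is big.

Choose an effective $\mathbb Q$-divisor representing each $E_\ell$, and represent $D_i$ and $S$ by the sums (3.2). **From now on these symbols denote actual effective divisors**, and $\le$ is the coefficientwise order. All the linear identities above hold for these divisors. In particular,
$$0\le D_i\le T_\ell\le S\qquad(i\in\ell).$$

We use maxima and minima of divisors. Given $\mathbb Q$-Cartier divisors $F_1,\dots,F_r$, clear denominators and pass to a model on which the fractional ideal $\sum\mathcal O(F_j)$ is invertible. This defines $M=\max_jF_j$, which is the coefficientwise maximum on this model and on all higher ones. The divisors $M-F_j$ are effective and have no common point. Therefore
$$\prod_j(M-F_j)=0,\qquad\text{and $M$ is nef if all the $F_j$ are nef.}\tag{3.3}$$
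Put $\min_jF_j=-\max_j(-F_j)$.

**Lemma 3.1.** *Let $\ell_1,\ell_2,\ell_3$ be distinct lines through a point $o$, and let $W=\max_rT_{\ell_r}$. Then $W^2D_o\lesssim1$.*

*Proof.* Write $E_r=E_{\ell_r}$ and $T_r=T_{\ell_r}$, and put $\Gamma=S-W=\min_rE_r$. Since $0\le\Gamma\le E_r$ for each $r$, (3.1) gives $\Gamma D_aD_b\approx0$ for all $a,b$.

If $j\ne o$, choose $r$ with $j\notin\ell_r$. Then $T_r\le W\le S$, and
$$S^2D_j-T_r^2D_j=E_r(S+T_r)D_j\approx0.$$
So $W^2D_j\approx S^2D_j$, and hence $\Gamma^2D_j\approx0$.

Put $c=-\Gamma^2D_o$ and $K=S-D_o/q$. The coefficient of $D_o$ in each of $E_1,E_2,E_3,K$ is $-\beta$. Thus
$$\Gamma^2E_r\approx\Gamma^2K\approx\beta c.$$
In both $E_2$ and $E_3$, each of the $q$ points of $\ell_1\setminus\{o\}$ has coefficient $q^{-2}$. By (3.1),
$$E_1E_2E_3\approx\frac{q(q-1)}{q^4}-\frac{2\beta}{q}=-\frac\beta q.$$
Expanding $\prod_r(E_r-\Gamma)=0$ now gives $\Gamma^3\approx3\beta c-\beta/q$.

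The divisor $K-\Gamma=\max_r(T_r-D_o/q)$ is nef by (3.3). Hence
$$0\le(K-\Gamma)^2\Gamma\approx-2\beta c+\Gamma^3\approx\beta(c-1/q).$$
Finally, $W^2D_o\approx S^2D_o-c\approx1+1/q-c\lesssim1$. ∎

Define nef divisors
$$H=\max_iD_i,\qquad H_\ell=\max_{i\in\ell}D_i,\qquad H_i=D_i.$$

**Proposition 3.2.** *We have $H^3\lesssim1$, $H_\ell^3\approx0$ and $HD_i^2\approx0$.*

*Proof.* The last two assertions follow from $H_\ell\le T_\ell$ and $H\le S$.

Let $a,b,c$ be distinct points of a line $\ell$, and let $\varepsilon>0$ be rational. We claim that for large $\nu$ there is an effective divisor $F\sim_{\mathbb Q}\varepsilon S$ on a model such that
$$D_c\le\max(D_a,D_b)+F.\tag{3.4}$$
Put $P=\max(D_a,D_b)$ and $P'=\max(D_a,D_b,D_c)$, so that $P\le P'\le T_\ell$. We compare their intersection numbers.

- We have $P'^3\approx0$, and $P'^2D_j\approx0$ for $j\in\ell$.
- For $j\notin\ell$, apply Lemma 3.1 to the lines joining $j$ to $a,b,c$. It gives $P'^2D_j\lesssim1\approx D_aD_bD_j\le P^2D_j$.
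- If $T_\ell D_iD_j$ does not tend to $0$, then $i\neq j$ and $\overline{ij}\ne\ell$. So $\overline{ij}$ misses $a$ or $b$, and $T_\ell D_iD_j\approx1\lesssim PD_iD_j$. Thus $PD_iD_j\approx P'D_iD_j$ for all $i,j$.

Therefore $(P+S)^3$ and $(P'+S)^3$ have the same positive limit. The mixed products lie between them. Apply Lemma 2.1 with $A=P+S$ and $B=P'+S\le2S$. It shows that $\varepsilon S-(P'-P)$ is eventually big, hence $\mathbb Q$-linearly equivalent to an effective divisor $F'$. Then $F=F'+P'-P$ satisfies (3.4).

Now fix a triangle $1,2,3$ and put $M=\max(D_1,D_2,D_3)$. Number the remaining points $4,\dots,n$, beginning with those on the sides of the triangle. Each is collinear with two earlier points. By (3.4) and induction,
$$H\le M+F_4+\dots+F_n,\qquad F_j\sim_{\mathbb Q}\varepsilon S.$$
So $H^3\le(M+n\varepsilon S)^3$ for large $\nu$. As $\varepsilon$ is arbitrary, $H^3\lesssim M^3$.

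Lemma 3.1, applied to three lines through $r$ that include two sides of the triangle, gives $M^2D_r\lesssim1$ for $r=1,2,3$. Also $MD_rD_s\ge D_1D_2D_3$ for $r\ne s$. Hence by (3.3),
$$M^3=\sum_rM^2D_r-\sum_{r<s}MD_rD_s+D_1D_2D_3\lesssim3-3+1=1.\qquad∎$$

### 3.3. An inequality for filtrations over $\mathbb C$

Let $V\ne0$ be a finite-dimensional vector space. A *filtration* is a function $\phi:V\setminus0\to\mathbb R$ such that each $V^{\phi\ge t}=\{\phi\ge t\}\cup\{0\}$ is a subspace. A basis is *adapted* to $\phi$ if each of these subspaces is spanned by a subset of it.

Any two filtrations $\phi,\psi$ have a common adapted basis $(e_j)$. Their *joint law* is the distribution of $(\phi(e_j),\psi(e_j))$ for a uniformly random $j$. It does not depend on the basis, since it gives the quadrant $[s,\infty)\times[t,\infty)$ the mass
$$\dim(V^{\phi\ge s}\cap V^{\psi\ge t})/\dim V.\tag{3.5}$$
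Let $d(\phi,\psi)^2$ be the mean of $(\phi(e_j)-\psi(e_j))^2$.

**Proposition 3.3.** *Let $\phi_i$ and $\phi_\ell$ be filtrations of a complex vector space, indexed by the points and lines of $\Pi$. Then*
$$\operatorname*{avg}_{i\in\ell}d(\phi_i,\phi_\ell)^2\ \ge\ \frac12\Big(1-\frac{\sqrt q}{q+1}\Big)\operatorname*{avg}_{i\notin\ell}d(\phi_i,\phi_\ell)^2.$$

This is where characteristic zero is essential. The tangent space argument below is standard in the theory of nonlinear spectral gaps [Wa, IN]. Izeki and Nayatani [IN] showed that the corresponding comparison fails for the building of $\mathrm{PGL}_3(\mathbb Q_p)$.

*Proof.* We first prove the inequality for points $h_z$ of a complete, simply connected Riemannian manifold of nonpositive curvature. Here $z$ runs over the points and lines of $\Pi$.

Let $h$ minimize $\sum_zd(h,h_z)^2$, and put $\xi_z=\exp_h^{-1}(h_z)$ and $\Xi=\sum_z|\xi_z|^2$. Then $\sum_z\xi_z=0$, and
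$$|\xi_z-\xi_{z'}|\le d(h_z,h_{z'})\le|\xi_z|+|\xi_{z'}|.$$
The incidence graph of $\Pi$ is connected and $(q+1)$-regular, with eigenvalues $\pm(q+1)$ and $\pm\sqrt q$. Therefore
$$\sum_{i\in\ell}d(h_i,h_\ell)^2\ge(q+1-\sqrt q)\,\Xi,\qquad\sum_{i\notin\ell}d(h_i,h_\ell)^2\le2q^2\,\Xi.$$
The two sums have $n(q+1)$ and $nq^2$ terms. This gives the inequality.

The Hermitian inner products on $V$ form such a manifold [BrH, II.10]. We normalize its metric as follows: if $(e_j)$ is orthonormal for $h$ and $(\exp(t_j)e_j)$ is orthonormal for $h'$, then $d(h,h')^2$ is the mean of the $t_j^2$.

For a filtration $\phi$, choose an adapted basis $(e_j)$, and let $h_\phi(t)$ make the vectors $\exp(t\phi(e_j))e_j$ orthonormal. A vector $e'$ of another adapted basis is a combination of those $e_j$ with $\phi(e_j)\ge\phi(e')$. So the transition matrix between the two rescaled bases stays bounded as $t\to+\infty$, and by symmetry so does its inverse. Changing the adapted basis therefore moves $h_\phi(t)$ a bounded distance.

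Using a common adapted basis, we conclude that
$$d(h_\phi(t),h_\psi(t))=t\,d(\phi,\psi)+O(1).$$
Apply the inequality to the points $h_{\phi_z}(t)$, divide by $t^2$, and let $t\to\infty$. ∎

### 3.4. Filtrations on spaces of sections

Work on a model on which $H$ and all the $H_\ell$ are defined. For a divisor $L$, let $R(L)$ be the space of rational functions $g$ with $\operatorname{div}g+L\ge0$, together with $0$. If $L$ is a nef $\mathbb Q$-divisor, then
$$\dim R(mL)=L^3m^3/6+o(m^3)$$
for large and divisible $m$ [La, §1.4].

Fix a rational $\delta\in(0,1)$. For a point or line $z$ and $t\in[0,1]$, put
$$U=R(mH),\qquad U'=R((1-\delta)mH),\qquad U_z^t=R\big(m((1-t)H+tH_z)\big).$$
The spaces $U_z^t$ decrease with $t$. Their images define a filtration $\phi_z$ of $V=U/U'$ with values in $[0,1]$.

Given a point $i$ and a line $\ell$, choose a triangle $1,2,3$ with $\ell=\overline{12}$. Choose it so that $i=1$ if $i\in\ell$, and $i=3$ if $i\notin\ell$. Let
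$$\Delta=\{y\in\mathbb R^3_{\ge0}:y_0\ge0\},\qquad\text{where }y_0=1-y_1-y_2-y_3.$$

**Lemma 3.4.** *If $m=m_\nu$ is sufficiently large and divisible for each $\nu$, then as $\nu\to\infty$ the joint law of $(\phi_i,\phi_\ell)$ converges to the law of*
$$(y_0+y_i,\ y_0+y_1+y_2),$$
*where $y$ is uniformly distributed in $\Delta\cap\{y_0\le\delta\}$.*

*Proof.* First fix $\nu$. Choose $r$ such that $rD_1,rD_2,rD_3$ are very ample on $X$, and choose general $g_j\in R(rD_j)$. These spaces contain the constants. By Bertini's theorem, for general $c\in\mathbb C^3$ the sections $g_j-c_j$ have exactly $N=r^3D_1D_2D_3$ common zeros, all outside the supports of the $D_j$. So the $g_j$ are algebraically independent, and $\mathbb C(X)$ has degree $N$ over $\mathbb C(g_1,g_2,g_3)$.

Choose a basis $u_1,\dots,u_N$ of this field extension. The complement of $D_1$ is affine. After multiplying by a common denominator, we may therefore assume that all $u_e\in R(m_0H)$ for some $m_0$. The functions
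$$u_eg^\alpha\in R\Big(m_0H+r\sum_j\alpha_jD_j\Big),\qquad 1\le e\le N,\quad\alpha\in\mathbb Z^3_{\ge0},$$
are linearly independent over $\mathbb C$.

Give $u_eg^\alpha$ the position $y=r\alpha/m$. Put $\eta=m_0/m$, and let $\mathcal B$ be the set of these functions with $y_0\ge\eta$. As $m\to\infty$, the number of members of $\mathcal B$ positioned in a polytope $Q\subseteq\Delta$ is
$$(D_1D_2D_3)\operatorname{vol}(Q)\,m^3+o(m^3).$$
Since $0\le D_j\le H$ and $D_1,D_2\le H_\ell\le H$, a member of $\mathcal B$ lies in each space below whenever it satisfies the stated condition.

| Space | Condition | Six times the volume of the region in $\Delta$, at $\eta=0$ |
|---|---|---|
| $U$ | none | $1$ |
| $U'$ | $y_0\ge\delta+\eta$ | $(1-\delta)^3$ |
| $U_i^t$ | $y_0+y_i\ge t+\eta$ | $(1-t)^3+3t(1-t)^2$ |
| $U_\ell^t$ | $y_0+y_1+y_2\ge t+\eta$ | $1-t^3$ |

Proposition 3.2 and monotonicity give the matching upper bounds $H^3\lesssim1$ and
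$$((1-t)H+tD_i)^3\lesssim(1-t)^3+3t(1-t)^2,\qquad((1-t)H+tH_\ell)^3\lesssim1-t^3.$$

Choose $m_\nu$ so that the errors in these dimension formulas and lattice point counts are at most $m_\nu^3/\nu$. We require this for all pairs $(i,\ell)$, all parameters in $[0,1]\cap\frac1{\nu!}\mathbb Z$, and all intersections of the corresponding regions. These are finitely many conditions for each $\nu$.

Since $D_1D_2D_3\approx1$, for each rational $t$ the indicated members of $\mathcal B$ span a subspace of codimension $o(m_\nu^3)$ in each space of the table. Under sums and intersections of subspaces, these codimensions at most add. So, up to $o(m_\nu^3)$, the dimensions of $V$ and of
$$\big((U_i^s+U')\cap(U_\ell^t+U')\big)/U'$$
are obtained by counting members of $\mathcal B$. Hence the masses (3.5) converge to the asserted ones for all rational $s,t\in[0,1]$. This implies convergence of the laws. ∎

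*End of the proof of Theorem A.* Apply Proposition 3.3 to the filtrations $\phi_i+\frac13$ and $\phi_\ell$. Let $\nu\to\infty$, and then let $\delta\to0$. In the limit, $y$ is uniform on the face $y_1+y_2+y_3=1$ of $\Delta$.

Let $\sigma^2>0$ be the common variance of $y_1,y_2,y_3$. For incident pairs, the squared distance tends to
$$\mathbb E\big(\tfrac13-y_2\big)^2=\sigma^2.$$
For nonincident pairs, it tends to
$$\mathbb E\big(\tfrac13+y_3-y_1-y_2\big)^2=4\,\mathbb E\big(y_3-\tfrac13\big)^2=4\sigma^2.$$
Proposition 3.3 gives $1\ge2\big(1-\frac{\sqrt q}{q+1}\big)$, that is, $2\sqrt q\ge q+1$. This is false for $q\ge2$. ∎

## 4. Universality: proof of Theorem C

### 4.1. The construction

Multiplying $M_0$ and $M_1$ by a positive rational does not affect condition (1). So we may assume that the row sums of $M_0+M_1$ are at most $1/4$.

Let $\tau_a(s)=(s+2a)/3$ for $a=0,1$, and let $\tau_w=\tau_{a_1}\circ\dots\circ\tau_{a_r}$. These maps act on measures by pushforward. Define a finite signed measure on $[0,1]$ by
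$$\mu_u=\sum_w(uM_wb)\,\delta_{\tau_w(1/2)}.$$
The points $\tau_w(1/2)$ are distinct, being the midpoints of the gaps of the Cantor set. So condition (1) says exactly that $\mu_u$ is a nonnegative measure. We have
$$\mu_u=(ub)\,\delta_{1/2}+\tau_0\mu_{uM_0}+\tau_1\mu_{uM_1}.\tag{4.1}$$
Write $\mu_u=\sum_ju_j\mu_j$, where $\mu_1,\dots,\mu_m$ are nonnegative measures. Put
$$\langle\mu,\mu'\rangle=\iint|s-t|\,d\mu(s)\,d\mu'(t),$$
so that $\langle\tau_a\mu,\tau_a\mu'\rangle=\frac13\langle\mu,\mu'\rangle$.

Let $\Lambda=\{0,\frac13,\frac12,\frac23,1\}$. Consider the lists of measures
$$\mathcal G=(\mu_j,\ \tau_0\mu_j,\ \tau_1\mu_j,\ \delta_s)_{j\le m,\ s\in\Lambda},\qquad\mathcal G_0=(\mu_j,\ \delta_0,\ \delta_1)_{j\le m}.$$
Let $W$ and $W_0$ be their real spans. Then $W$ contains $W_0$ and both $\tau_aW_0$.

For $h\in\mathbb R^3$, write $[h]$ for the segment from $0$ to $h$. We write six times the mixed volume as a product, so that $[h][h'][h'']=|\det(h,h',h'')|$. Put $e(s)=(s,1,0)$ and $e'(s)=(s,0,1)$. A nonnegative measure $\mu$ defines two planar zonoids
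$$Z(\mu)=\int[e(s)]\,d\mu(s),\qquad Z'(\mu)=\int[e'(s)]\,d\mu(s).$$

Let $K_1,\dots,K_{n-1}$ be the following $4m+221$ zonoids.

- The $Z(\mu)$ for $\mu\in\mathcal G$, and the $Z'(\mu)$ for $\mu\in\mathcal G_0$.
- The four segments $[h]$ for $h$ equal to $g=(0,1,-1)$, $g_0=(0,3,-1)$, $g_1=(2,3,-1)$ and $g_*=(2,0,1)$.
- Seven further segments for each of the $30$ choices of $r\in\Lambda$ and a pair $\{s,t\}\subset\Lambda\setminus\{r\}$, defined next.

Write $e(r)=p+p'$, with $p$ a multiple of $e(s)$ and $p'$ a multiple of $e(t)$. For a large integer $N$, put
$$x=\tfrac12(p-p')+Ng_*,\qquad y=\tfrac12(p-p')+2Ng_*,\qquad z=p'+Ng_*.$$
These vectors are linearly independent. The seven segments are the summands of
$$A_{rst}=[x]+[y]+[z]+[x+y+z],\qquad B_{rst}=[x+y]+[x+z]+[y+z],$$
which correspond to the two sides of Hlawka's inequality. We choose $N$ so that each of the seven vectors satisfies
$$|h_1|>|h_2|+|h_3|.\tag{4.2}$$
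This is possible because $g_*$ satisfies (4.2).

Let $K_n$ be the formal combination $\sum_ju_jZ(\mu_j)$. Define, by multilinear expansion,
$$f_u=\tfrac16(x_1K_1+\dots+x_nK_n)^3.$$

**Lemma 4.1.** *All triple products of $K_1,\dots,K_{n-1}$ are rational, and they can be computed from $M_0,M_1,b$.*

*Proof.* By (4.1), the vector of masses of the $\mu_j$ is the fixed point of an explicit rational affine contraction. The same then holds for the vector of first moments. The pairing of two measures lying on opposite sides of a point is a bilinear expression in their masses and first moments. So the matrix $Q=(\langle\mu_j,\mu_l\rangle)$ satisfies
$$Q=\tfrac13\sum_aM_aQM_a^T+(\text{a known rational matrix}).$$
This is again a contraction, and it determines $Q$.

Put $\psi(s)=(\langle\mu_j,\delta_s\rangle)_j$. If $s\in[\frac13,\frac23]$ or $s\notin(0,1)$, then $\psi(s)$ is given by masses and moments. For $s\in[0,1]$, the difference $\psi(\tau_as)-\frac13M_a\psi(s)$ is a known rational affine function of $s$. A rational number has an eventually periodic ternary expansion. So for rational $s$ these relations give a finite contracting linear system that determines $\psi(s)$.

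We can therefore compute all pairings among members of $\mathcal G$. We can also compute the integral of the absolute value of any rational affine function against a member of $\mathcal G$. These integrals give the products $Z(\mu)[h][h']$ and $Z'(\mu)[h][h']$. Next,
$$Z(\mu)Z(\mu')[h]=|h_3|\langle\mu,\mu'\rangle,\qquad Z'(\mu)Z'(\mu')[h]=|h_2|\langle\mu,\mu'\rangle.\tag{4.3}$$
Integrating over $h$ gives all products of three bodies of type $Z$ or $Z'$. Finally,
$$Z(\mu)Z'(\mu')[h]=\iint|h_1-sh_2-th_3|\,d\mu(s)\,d\mu'(t).$$
This equals $\langle\mu,\mu'\rangle$ for $h=g$, and $3\langle\mu,\tau_a\mu'\rangle$ for $h=g_a$. For the remaining $h$, the expression inside the absolute value has constant sign by (4.2), so the integral is given by masses and moments. ∎

If condition (1) holds, then $K_n$ is the zonoid $Z(\mu_u)$, which gives (2). Condition (2) implies (3) by the inclusions in Section 1. It remains to prove that (3) implies (1).

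### 4.2. Limit volume functions on surfaces

Take an approximating sequence $(X_\nu,D_{i,\nu})$ for $f_u$. We identify a formal combination $L=\sum l_iK_i$ with the sequence of classes $\sum l_iD_{i,\nu}$. Triple intersection numbers of these classes converge to the corresponding products of bodies. Call $L$ *positive* if all $l_i\ge0$; its classes are then nef. Put $S=\sum_{i=1}^nK_i$.

Let $G$ be one of $[g],[g_0],[g_1],[g_*]$. Choose $r$ with $rG$ very ample on $X_\nu$, and take the geometric generic member of $|rG|$. It is an integral surface over an algebraically closed extension of $k$. By Bertini's theorem [Jo, Théorème 6.3], its preimage in any model of $X_\nu$ is irreducible and birational to it. This preimage lies in no divisor defined over $k$.

Let $\Sigma_G$ be a resolution of this surface. Then big classes on $X_\nu$ restrict to big classes on $\Sigma_G$, and nef minorants restrict to nef minorants. We divide all intersection numbers and volumes on $\Sigma_G$ by $r$, so that $L\cdot L'=LL'G$.

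Let $v_{G,\nu}(L)$ be the volume of $L$ on $\Sigma_G$. If all $|l_i|\le C$, then (F3) bounds the $i$th partial derivative of $v_{G,\nu}$ on the big cone by $2C\,SD_iG$. So these functions are uniformly Lipschitz on bounded sets. After passing to a subsequence, they converge locally uniformly to a continuous function $v_G$, homogeneous of degree two.

Call $L$ *$G$-effective* if, for each $\varepsilon>0$, the class $L+\varepsilon S$ is big on $\Sigma_G$ for all large $\nu$. The $G$-effective combinations form a closed convex cone containing the positive ones. Adding a $G$-effective combination does not decrease $v_G$. We record three properties.

**(a)** If $\lim L^2G>0$ and $\lim LSG>0$, then $L$ is eventually big on $\Sigma_G$, and $v_G(L)\ge\lim L^2G$. This follows from Riemann–Roch.

**(b)** If $(L-L')GD_i\approx0$ for all $i$, then $\pm(L-L')$ are $G$-effective, by (a) applied to $\varepsilon S\pm(L-L')$. Hence $v_G(L)=v_G(L')$. This applies whenever $L$ and $L'$, viewed as virtual bodies, have the same projection along $G$.

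**(c)** Let $Q$ be positive with $\lim Q^2G>0$. Then $L$ is $G$-effective if and only if $v_G(L+\varepsilon Q)>0$ for all $\varepsilon>0$. Indeed, if $L$ is $G$-effective, then $v_G(L+\varepsilon Q)\ge v_G(\varepsilon Q)>0$. The converse holds because $CS-Q$ is positive for large $C$.

The area of a projection of a planar body depends on the direction only through a scalar factor. The next lemma shows that the limit volumes behave in the same way, even for classes that are not nef.

**Lemma 4.2.** *If $L$ is a real combination of the $Z(\mu)$ with $\mu\in\mathcal G$, then $v_{[h]}(L)$ is the same for $h=g,g_0,g_1,g_*$. If $L$ is a real combination of the $Z'(\mu)$ with $\mu\in\mathcal G_0$, then $v_{[g_a]}(L)=3v_{[g]}(L)$.*

*Proof.* Let $G,G'$ be two of the segments in question. Write $L=A-B$, where $A$ and $B$ are positive combinations of the listed bodies of the given type and $B$ is two-dimensional. All triple products of $A$ and $B$ tend to $0$, and so do the products $G^2D_i$. The numbers $GB^2$ and $G'B^2$ have positive limits.

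Fix $\eta>0$, and put
$$L_t=A+\eta G-tB,\qquad\eta_\nu=\frac{(A+\eta G)B^2}{GB^2}\approx\eta.$$
For $t\ge0$, every nef minorant $P$ of $L_t$ satisfies $PB^2\le\eta_\nu GB^2$. By (F1),
$$P^2B\le\frac{2(PB^2)(PGB)}{GB^2}\le2\eta_\nu\,PGB.$$
Apply (F3) on $X_\nu$ and on $\Sigma_G$. As long as $L_t$ is big, we get
$$-\frac d{dt}\operatorname{vol}(L_t)\le-3\eta_\nu\frac d{dt}v_{G,\nu}(L_t).$$
So $\operatorname{vol}(L_t)-3\eta_\nu v_{G,\nu}(L_t)$ is nondecreasing in this range. It remains nondecreasing afterwards, since its first term is then zero. At $t=0$ it equals
$$(A+\eta G)^3-3\eta_\nu(A+\eta G)^2G\approx0.$$
Taking $t=1$, we obtain
$$3\eta\,v_G(L+\eta G)\lesssim\operatorname{vol}(L+\eta G).$$

On the other hand, for every nef minorant $P$ of $L+\eta G$, (F2) gives
$$(P^3)(G'B^2)\le3(P^2G')(PB^2)\le3\eta_\nu(GB^2)\,v_{G',\nu}(L+\eta G).$$
By (F3), this bounds $\operatorname{vol}(L+\eta G)$ from above. Combine the two estimates, divide by $3\eta$, and let $\eta\to0$. We obtain
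$$\frac{v_G(L)}{\lim GB^2}\le\frac{v_{G'}(L)}{\lim G'B^2}.$$
By symmetry, equality holds. The lemma now follows from (4.3). ∎

### 4.3. Effective measures

For $\mu\in W$, let $Z(\mu)$ be any combination of the listed bodies of type $Z$ that represents $\mu$. Define $Z'(\mu)$ likewise for $\mu\in W_0$. Put
$$v(\mu)=v_{[g]}(Z(\mu)).$$
Write $\mu\succeq0$ if $Z(\mu)$ is $[g]$-effective, and $\mu\preceq\mu'$ if $\mu'-\mu\succeq0$. By (b), these definitions do not depend on the chosen combination. By (c) and Lemma 4.2, using $[g_*]$ in place of $[g]$ gives the same relation.

For $\mu\in W_0$ we have
$$v(\tau_a\mu)=\tfrac13v(\mu),\qquad\text{and}\qquad\mu\succeq0\ \Longrightarrow\ \tau_a\mu\succeq0.\tag{4.4}$$
Indeed, $e(s)-e'(s)=g$ and $3e(\tau_as)-e'(s)=g_a$. So (b) and Lemma 4.2 give
$$v(\mu)=v_{[g]}(Z'(\mu))=\tfrac13v_{[g_a]}(Z'(\mu))=\tfrac13v_{[g_a]}(3Z(\tau_a\mu))=3v(\tau_a\mu).$$
The implication in (4.4) follows from (c), applied with $Q=Z(\rho)$ and $Q=Z(\tau_a\rho)$, where $\rho=\delta_0+\delta_1$.

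For $s\ne t$ in $\Lambda$, define a linear operator $\pi_{s,t}$ on measures on $[0,1]$ by integrating the rule
$$\pi_{s,t}\delta_r=\frac{|r-t|}{|s-t|}\,\delta_s+\frac{|r-s|}{|s-t|}\,\delta_t.$$

**Lemma 4.3.** *For $r\in\Lambda$ we have $\delta_r\preceq\pi_{s,t}\delta_r$. For every $j$ we have $\mu_j\preceq\pi_{0,1}\mu_j$.*

*Proof.* For the first assertion, we may assume $r\notin\{s,t\}$. Put $A=A_{rst}$ and $B=B_{rst}$. Up to translation, these bodies have the same projection along each of the four summands of $A$. So $A^3$, $A^2B$ and $AB^2$ have the same positive limit. By Lemma 2.1, $A-B$ is $[g_*]$-effective.

Along $g_*$, the combination $A-B$ has the same projection as
$$[p]+[p']-[p+p'],$$
which is a translate of $Z(\pi_{s,t}\delta_r-\delta_r)$. The first assertion follows from (b).

For the second, write $\pi=\pi_{0,1}$ and $\rho=\delta_0+\delta_1$. By (a), the statement
$$\mu_j\preceq\pi\mu_j+\varepsilon\rho\quad\text{for all }j\tag{4.5}$$
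holds for large $\varepsilon$. If it holds for some $\varepsilon>0$, then (4.1) and (4.4) give
$$\mu_j\preceq b_j\delta_{1/2}+\sum_{a,l}(M_a)_{jl}\,\tau_a(\pi\mu_l+\varepsilon\rho).$$
The right side is a nonnegative measure on $\Lambda$. By the first assertion, it is $\preceq$ its image under $\pi$.

The operator $\pi$ preserves the mass and the first moment of a measure, and depends only on these. So this image is $\pi\mu_j$ plus a nonnegative measure on $\{0,1\}$. The latter has mass at most $\varepsilon/2$, by our bound on the row sums. Thus (4.5) holds for $\varepsilon/2$. Iterating and using closedness of the cone, we obtain (4.5) for $\varepsilon=0$. ∎

### 4.4. The recursion

Call $\mu\in W$ *tight* if $v(\mu)=\langle\mu,\mu\rangle>0$. This is the limiting form of being nef and big. By (4.4), a measure $\mu\in W_0$ is tight if and only if $\tau_a\mu$ is tight.

**Lemma 4.4.** *Let $\mu$ be tight, and let $\phi\succeq0$.*

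1. *We have $\langle\mu,\phi\rangle\ge0$.*
2. *Let $\gamma,\alpha,\alpha'$ be nonnegative combinations of members of $\mathcal G$. If $\mu+\gamma+\phi=\alpha-\alpha'$ and $\langle\alpha',\phi\rangle=0$, then $\mu+\gamma+\phi$ is tight.*

*Proof.* We work on $\Sigma_{[g]}$. The class $L=Z(\mu)$ is eventually big. Let $L=P+N$ be its Zariski decomposition. Then $P^2\to v(\mu)>0$, and so $N^2=L^2-P^2\to0$.

The intersection form is negative definite on $P^\perp$. Apply the Cauchy–Schwarz inequality there to $N$ and to the projection of $S$. This gives
$$(N\cdot S)^2\le-N^2\,\frac{(P\cdot S)^2}{P^2}\le-N^2\,\frac{(L\cdot S)^2}{P^2}\longrightarrow0.$$
Hence $N\cdot D_i\to0$ for every $i$.

For (1), we have
$$L\cdot(Z(\phi)+\varepsilon S)\approx P\cdot(Z(\phi)+\varepsilon S),$$
and the right side is eventually nonnegative. Let $\varepsilon\to0$.

For (2), let $C,A,B$ be positive combinations representing $\gamma,\alpha,\alpha'$. Put $L'=A-B$ and $F=L'-L-C$, so that $F$ represents $\phi$. For large $\nu$, the class $F+\varepsilon S$ is represented by an effective $\mathbb R$-divisor $F_\varepsilon$. Then
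$$L'+\varepsilon S=(P+C)+(N+F_\varepsilon),$$
and $P+C$ is nef. So the negative part $N'$ of $L'+\varepsilon S$ satisfies $N'\le N+F_\varepsilon$. Therefore
$$0\le v_{[g],\nu}(L'+\varepsilon S)-(L'+\varepsilon S)^2=-(L'+\varepsilon S)\cdot N'\le B\cdot N'\le B\cdot(N+F_\varepsilon).$$
Since $\langle\alpha',\phi\rangle=0$, the right side tends to $\varepsilon\lim B\cdot S$. Letting $\varepsilon\to0$ gives $v(\mu')=\langle\mu',\mu'\rangle$ for $\mu'=\mu+\gamma+\phi$. Finally, $v(\mu')\ge v(\mu)>0$. ∎

*End of the proof of Theorem C.* Call a row vector $u'$ *good* if
$$\mu=\mu_{u'}+c_0\delta_0+c_1\delta_1$$
is tight for some real $c_0,c_1$. We prove three statements.

**The vector $u$ is good.** The combination $L=K_n+Z(\delta_0)+Z(\delta_1)$ is positive, so its classes are nef. Thus
$$v_{[g]}(L)=\lim L^2[g]\ge2\langle\delta_0,\delta_1\rangle>0.$$
By (b), $\mu_u+\delta_0+\delta_1$ is tight.

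**If $u'$ is good, then $u'b\ge0$.** By Lemma 4.3, $\phi=\delta_{1/3}+\delta_{2/3}-2\delta_{1/2}\succeq0$. The function $t\mapsto\langle\phi,\delta_t\rangle$ vanishes outside $(\frac13,\frac23)$ and equals $\frac13$ at $t=\frac12$. By (4.1) and Lemma 4.4(1),
$$0\le\langle\mu,\phi\rangle=\tfrac13u'b.$$

**If $u'$ is good, then $u'M_0$ and $u'M_1$ are good.** By (4.1), we can write
$$\mu=\tau_0\mu_{u'M_0}+c_0\delta_0+\omega-\gamma,$$
where $\omega$ and $\gamma$ are nonnegative combinations of $\delta_{1/2}$, $\delta_1$ and the $\tau_1\mu_j$. Put $\pi=\pi_{0,1/3}$ and $\phi=\pi\omega-\omega$. For $r\ge\frac13$,
$$\pi\delta_r=(3r-1)\,\delta_0+3r\,\delta_{1/3}.\tag{4.6}$$
This is affine in $r$. So Lemma 4.3 and (4.4) give
$$\tau_1\mu_j\preceq\tau_1\pi_{0,1}\mu_j\preceq\pi\tau_1\pi_{0,1}\mu_j=\pi\tau_1\mu_j.$$
Lemma 4.3 also gives $\delta_{1/2}\preceq\pi\delta_{1/2}$ and $\delta_1\preceq\pi\delta_1$. Hence $\phi\succeq0$.

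By (4.6), $\langle\pi\delta_r,\delta_t\rangle=r-t=\langle\delta_r,\delta_t\rangle$ whenever $0\le t\le\frac13\le r$. So $\phi$ is orthogonal to every measure supported in $[0,\frac13]$. For suitable $c_0',c_1'$ we have
$$\mu+\gamma+\phi=\tau_0\big(\mu_{u'M_0}+c_0'\delta_0+c_1'\delta_1\big).$$
This is a combination of $\delta_0$, $\delta_{1/3}$ and the $\tau_0\mu_j$, all of which are orthogonal to $\phi$. It is tight by Lemma 4.4(2), so $u'M_0$ is good. The argument for $u'M_1$ is the mirror image, with $\pi_{2/3,1}$ in place of $\pi_{0,1/3}$.

By induction, $uM_w$ is good for every word $w$. Hence $uM_wb\ge0$ for every $w$, which is condition (1). ∎
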